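\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Polyhedral Surfaces with $n$ Vertices and Genus of Order $n^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest genus $\gamma(n)$ of a polyhedral surface in $\R^3$ with at most $n$ vertices. McMullen, Schulz, and Wills proved in 1983 that $\gamma(n)=\Omega(n\log n)$, and it has been open whether faster growth is possible. We prove that $\gamma(n)\geq n^{3/2}/(3\sqrt6)-O(n)$, and that the orientable surface of genus $g$ has a polyhedral embedding with $O(g^{2/3})$ vertices. Our surfaces are explicit. They lie in the boundaries of simplicial $4$-polytopes obtained from a join of two cycles by adding an independent set of vertices. For surfaces of this kind, we show that the exponent $3/2$ is best possible.
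\end{abstract}

\section{Introduction}

A \emph{polyhedral surface} is a closed connected surface in $\R^3$ made of finitely many flat triangles, any two of which are disjoint or meet in a common vertex or edge. Allowing convex polygons as faces would change nothing below, since they can be triangulated without new vertices. Such a surface is orientable, so its topology is determined by its genus. This paper is about how large the genus can be in terms of the number of vertices.

For abstract triangulations the answer is classical. Euler's formula shows that a triangulated orientable surface with $n$ vertices has genus at most $(n-3)(n-4)/12$, and the Map Color Theorem shows that this is attained for infinitely many $n$ \cite{Ringel}. Flat triangles impose real restrictions. The $7$-vertex torus is realized by Cs\'asz\'ar's polyhedron \cite{Csaszar}, but no $12$-vertex triangulation of genus $6$ can be realized in $\R^3$ \cite{BGO,Schewe}. We refer to \cite{Ziegler-surfaces} for the history of the following problem.

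\begin{problem}\label{prob}
Let
\[
\gamma(n)=\max\{g:\text{some polyhedral surface of genus $g$ has at most $n$ vertices}\}.
\]
How fast does $\gamma(n)$ grow? In particular, can it grow faster than $n\log n$, or even as fast as $n^{1+\eps}$ for some $\eps>0$?
\end{problem}

McMullen, Schulz, and Wills \cite{MSW} constructed polyhedral surfaces with $2^r$ vertices and genus $1+(r-4)2^{r-3}$, so that $\gamma(n)=\Omega(n\log n)$. These surfaces were later found in the boundaries of neighborly cubical $4$-polytopes \cite{JR,Ziegler-surfaces}, and related families lie in projections of wedge products \cite{RZ}. To our knowledge, the order $n\log n$ has not been improved since 1983.

We answer the second question of Problem~\ref{prob} in the affirmative.

\begin{theorem}\label{thm:main}
For every $h\geq2$ there is a simplicial $4$-polytope with $6h^2$ vertices whose boundary complex contains a closed orientable surface of genus $(h-1)^2(2h+1)$ passing through all the vertices. In particular,
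\[
\gamma(n)\geq\frac{n^{3/2}}{3\sqrt6}-O(n).
\]
\end{theorem}

The construction of \cite{MSW} uses on the order of $g/\log g$ vertices for genus $g$. We reduce this number for all large genera.

\begin{theorem}\label{thm:every}
The closed orientable surface of genus $g\geq1$ can be realized as a polyhedral surface with at most $(54g^2)^{1/3}+O(g^{4/9})$ vertices.
\end{theorem}

Our starting point is an idea of De Loera, Fang, Lu, Wei, and Zheng \cite{DFLWZ}. Shah \cite{Shah} had built flag spheres with large independent sets from neighborly cubical spheres, with a logarithmic gain. The authors of \cite{DFLWZ} obtained a polynomial gain by starting instead from a join of two cycles. They select every second vertex of each cycle and subdivide the edges between the selected vertices. These subdivisions do not interact, so they create quadratically many pairwise nonadjacent vertices.

We make the same change of starting point in Problem~\ref{prob}. We take the join of two $2m$-cycles, realized as the boundary of a $4$-polytope, and subdivide half of the edges between selected vertices, in a checkerboard pattern. Each new vertex is pushed outward almost to the point where it would become adjacent to another one. Each unselected vertex of the two cycles is then split into $h-1$ nearby vertices. The result has $\Theta(mh+m^2)$ vertices, and $2m^2h$ of its triangles form a closed surface. Taking $m=2h$ gives Theorem~\ref{thm:main}.

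The exponent $3/2$ has appeared in two related problems. K\'arolyi and Solymosi \cite{KS}, addressing a question of Kalai, found $\Omega(n^{3/2})$ triangles on $n$ points of $\R^3$, any two of which meet in at most a common vertex. Nevo, Santos, and Wilson \cite{NSW} constructed $4$-polytopes with $\Omega(n^{3/2})$ non-simplicial facets by placing new vertices in Aztec diamonds inside a join of two paths. Our diamond-shaped regions are borrowed from their work. Neither construction yields a surface, for which each edge must lie in two triangles and each vertex link must be a single cycle. We achieve this by using slightly unequal diamonds that share their sides.

Finally, we show that no better exponent can be obtained by adding an independent set of vertices to a join of two polygons.

\begin{theorem}\label{thm:upper}
Let $Q$ be a $4$-polytope with $n$ vertices and vertex set $A\sqcup B\sqcup C$. Assume that $A\subset\R^2\times\{0\}$ and $B\subset\{0\}\times\R^2$ are the vertex sets of convex polygons, each with the origin in its relative interior. Let $M$ be a triangulated closed connected surface in the boundary complex of $Q$, such that no edge of $M$ has both ends in $C$. Then the genus of $M$ is at most $4(n/3)^{3/2}+2n$.
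\end{theorem}

The surfaces of Theorem~\ref{thm:main} satisfy these hypotheses, so the largest genus in this class is $\Theta(n^{3/2})$. We do not determine the order of $\gamma(n)$ itself, for which the upper bound remains quadratic.

\medskip
\noindent{\bf Structure of the paper:} Section~2 fixes notation and recalls three standard facts about polytopes. Section~3 defines the surfaces as abstract complexes. In Section~4 we place them in the boundaries of $4$-polytopes and prove Theorems~\ref{thm:main} and~\ref{thm:every}. Section~5 proves Theorem~\ref{thm:upper}, and Section~6 discusses what remains open. Small cases are listed in Appendix~\ref{app}.

\section{Basic notation}

\subsection{Surfaces and their face numbers}

We write $f_i(M)$ for the number of $i$-dimensional faces of a simplicial complex $M$, and we abbreviate an edge by $uv$ and a triangle by $uvw$. The \emph{link} $\lk(v,M)$ of a vertex $v$ consists of the faces $F$ with $v\notin F$ and $F\cup\{v\}\in M$. A finite connected complex is a closed surface if and only if the link of every vertex is a cycle. In that case $2f_1=3f_2$. A closed surface that embeds in $\R^3$ is orientable, and Euler's formula gives its genus as
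\begin{equation}\label{eq:genus}
g(M)=1+\frac{f_2(M)}4-\frac{f_0(M)}2 .
\end{equation}

\subsection{Polytopes}

Let $D\subset\R^2$ be a convex polygon with the origin in its interior. Each side of $D$ has the form $\{\xi\in D:\langle\alpha,\xi\rangle=1\}$ for a unique $\alpha$. These vectors $\alpha$ are the vertices of the \emph{polar polygon} $D^\circ$, and $D^{\circ\circ}=D$. We use the following standard facts; see \cite{Ziegler-book}.

\begin{lemma}\label{lm:standard}
\begin{enumerate}
\item Every $2$-dimensional simplicial subcomplex of the boundary complex of a $4$-polytope can be realized in $\R^3$ with flat triangles, by means of a Schlegel diagram.
\item Let $X\subset\R^4$ be finite, and let $T\subset X$ be affinely independent. If a supporting hyperplane of $\conv X$ meets $X$ exactly in $T$, then such a hyperplane still exists after any sufficiently small perturbation of the points of $X$.
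\item Let $Q_1$ and $Q_2$ be simplicial $4$-polytopes. Identify a facet of $Q_1$ with a facet of $Q_2$ by any bijection of their vertices. The union of the two boundary complexes, with this facet removed, is isomorphic to the boundary complex of a simplicial $4$-polytope, called a \emph{connected sum} of $Q_1$ and $Q_2$.
\end{enumerate}
\end{lemma}

\section{The surfaces $M(m,h)$}

Throughout Sections~3 and~4, $m\geq4$ is an even integer and $h\geq2$ is an integer. For $\eps\in\{+1,-1\}$, consider the tilted rectangle and its boundary lattice points
\[
R_\eps=\{(u,v)\in\R^2:\ |u-v|\leq h,\ |u+v|\leq h+\eps\},
\qquad
E_\eps=\Z^2\cap\partial R_\eps .
\]
We also write $R_\pm$ and $E_\pm$. The following properties are immediate.
\begin{itemize}
\item The corners of $R_\eps$ have non-integer coordinates. Points of $E_+$ satisfy $|u|,|v|\leq h$, and points of $E_-$ satisfy $|u|,|v|\leq h-1$.
\item The two sides with $|u+v|=h+\eps$ contain $h$ lattice points each, and the other two contain $h+\eps$ each. Thus $|E_\eps|=4h+2\eps$.
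\item Call a line $u=u_0$ with $u_0\in\Z$ a \emph{column}, and a line $v=v_0$ with $v_0\in\Z$ a \emph{row}. A column or row that meets $R_\eps$ meets its boundary in exactly two points, and both belong to $E_\eps$.
\end{itemize}

A \emph{center} is a pair $(i,j)\in\Z_m\times\Z_m$ with $i\equiv j\pmod2$. Its \emph{sign} is $\eps(i,j)=(-1)^i$. There are $m^2/4$ centers of each sign.

\begin{definition}
The complex $M(m,h)$ has vertices $a_x$ and $b_y$ for $x,y\in\Z_{mh}$, and a vertex $c_{ij}$ for each center $(i,j)$. Its facets are the triangles
\[
c_{ij}\,a_{hi+u}\,b_{hj+v},\qquad (i,j)\text{ a center},\quad (u,v)\in E_{\eps(i,j)} .
\]
\end{definition}

Since $2h<mh$, different choices of $(i,j)$ and $(u,v)$ give different triangles. One may picture a copy of $R_{\eps(i,j)}$ centered at the point $(hi,hj)$ of the torus $(\R/mh\Z)^2$. Each lattice point on its boundary gives a triangle with apex $c_{ij}$.

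We check the vertex links, beginning with those of the apexes. The first lemma is the familiar billiard argument for a rectangle with coprime sides, and it is the reason for the term $\eps$ in the definition of $R_\eps$.

\begin{lemma}\label{lm:link-c}
The link of $c_{ij}$ in $M(m,h)$ is a cycle.
\end{lemma}

\begin{proof}
Let $\eps=\eps(i,j)$. The vertices of the link correspond to the columns and rows meeting $R_\eps$. Its edges correspond to the points of $E_\eps$, each point joining its column to its row. Hence the link is $2$-regular, and we only need to show that it is connected.

Travel clockwise along $\partial R_\eps$ from the leftmost corner. Let $p$ and $q$ be the numbers of lattice points on the first and second sides. Then $\{p,q\}=\{h,h+\eps\}$, so $\gcd(p,q)=1$. Label the points of $E_\eps$ by $0,1,2,\dots\in\Z_{2(p+q)}$ in the order in which they are visited. The points $s$ and $-1-s$ lie in a common column, and the points $s$ and $2p-1-s$ lie in a common row.

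Composing these two involutions gives $s\mapsto s+2p$. Because $\gcd(p,p+q)=1$, the orbits of this map are the even residues and the odd residues. The involution $s\mapsto-1-s$ exchanges them. So all edges of the link lie in one component.
\end{proof}

\begin{lemma}\label{lm:link-a}
The links of $a_x$ and $b_y$ in $M(m,h)$ are cycles of length $m$, $2m$, or $3m$.
\end{lemma}

\begin{proof}
The maps $(x,y)\mapsto(y,x)$, $(x,y)\mapsto(-x,-y)$, and $(x,y)\mapsto(x+2h,y)$ permute the rectangles on the torus, so they induce automorphisms of $M(m,h)$. It therefore suffices to consider $a_x$ with $0\leq x\leq h$.

The column $u$ meets $R_\eps$ in the interval
\[
I_\eps(u)=\bigl[\max(u-h,\,-u-h-\eps),\ \min(u+h,\,-u+h+\eps)\bigr],
\]
which may be empty. A center $(i,j)$ of sign $\eps$ whose rectangle meets the column $x$ determines the arc $hj+I_\eps(x-hi)$ of the circle $\R/mh\Z$. If this arc has endpoints $y$ and $y'$, then the center contributes the path $b_y,c_{ij},b_{y'}$ to the link of $a_x$. The link is the union of these paths. Hence it is a cycle provided that the arcs tile the circle and there are at least two of them.

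We list the arcs. In each case $j$ runs over the even elements of $\Z_m$.

If $x=0$, the only centers involved are $(0,j)$, with arcs $hj+[-h,h]$.

If $1\leq x\leq h-1$, the centers $(0,j)$ and $(1,j+1)$ give, respectively,
\[
hj+[x-h,\ h+1-x],\qquad hj+[h+1-x,\ h+x].
\]

If $x=h$, the centers $(2,j)$, $(0,j)$, and $(1,j+1)$ give, respectively,
\[
hj+[-1,0],\qquad hj+[0,1],\qquad hj+[1,\ 2h-1].
\]

In each case the arcs listed for a fixed $j$ have positive length, follow one another, and have total length $2h$. As $j$ takes its $m/2\geq2$ values, they tile the circle. The three cases give cycles of length $m$, $2m$, and $3m$.
\end{proof}

\begin{proposition}\label{prop:surface}
The complex $M(m,h)$ is a closed connected surface with
\[
f_0=2mh+\frac{m^2}2,\qquad f_1=3m^2h,\qquad f_2=2m^2h.
\]
\end{proposition}

\begin{proof}
All vertex links are cycles by Lemmas~\ref{lm:link-c} and~\ref{lm:link-a}. By the second case in the proof of Lemma~\ref{lm:link-a} and by symmetry, $a_{hi+1}$ is adjacent to all apexes with first index $i$ or $i+1$. Thus all apexes lie in one component. Every other vertex is adjacent to an apex, so the complex is connected. Finally,
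\[
f_2=\frac{m^2}4(4h+2)+\frac{m^2}4(4h-2)=2m^2h. \qedhere
\]
\end{proof}

\section{The lower bound on $\gamma(n)$}

We now show that $M(m,h)$ is a subcomplex of the boundary of a $4$-polytope. We will exhibit a supporting hyperplane for each triangle, so it is convenient to describe the polar of the two polygons first.

\subsection{The polygon}

For $i\in\Z_m$ and a small $\delta>0$, set
\[
p_i=\Bigl(\cos\frac{2\pi i}m,\ \sin\frac{2\pi i}m\Bigr),
\qquad
F_i(\xi)=\frac{1-\langle p_i,\xi\rangle}{\delta}\quad(\xi\in\R^2).
\]
The inequalities $F_i\geq0$ define a regular $m$-gon that does not depend on $\delta$. We cut off its corners and put
\[
D=\{\xi\in\R^2:\ F_i(\xi)\geq0\ \text{ and }\ F_i(\xi)+F_{i+1}(\xi)\geq h-1\ \text{ for all }i\}.
\]
Fix $\delta<1/h$ so small that $D$ is a $2m$-gon with the origin in its interior, and that for every $\xi\in D$,
\begin{equation}\label{eq:local}
F_i(\xi)\leq h\ \text{ and }\ F_{i'}(\xi)\leq h\quad\Longrightarrow\quad i'-i\in\{-1,0,1\}.
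\end{equation}
This is possible because nonadjacent sides of the $m$-gon are disjoint.

The sides of $D$ alternate between \emph{long} sides, on which $F_i=0$, and \emph{short} sides, on which $F_i+F_{i+1}=h-1$. We divide each short side into $h-1$ equal parts. This splits $\partial D$ into $mh$ segments $e_x$, $x\in\Z_{mh}$, which we label in cyclic order:
\begin{align*}
e_{hi}&=\{\xi\in D: F_i=0\},\\
e_{hi+u}&=\{\xi\in D: F_i+F_{i+1}=h-1,\ u-1\leq F_i\leq u\}\qquad(1\leq u\leq h-1).
\end{align*}
We claim that
\begin{equation}\label{eq:range}
F_i(e_{hi})=\{0\},\qquad F_i(e_{hi+u})\supseteq\bigl[\,|u|-1,\ |u|\,\bigr]\quad\text{for }1\leq|u|\leq h .
\end{equation}
For $|u|\leq h-1$ this follows from the definitions. The long side $e_{hi\pm h}$ has one endpoint where $F_i=h-1$. At its other endpoint $F_{i\pm2}=h-1$, so $F_i>h$ there by \eqref{eq:local}. This proves the claim for $|u|=h$.

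Set $t_{+1}=h-\frac23$ and $t_{-1}=h-\frac53$. To each center we attach the affine function
\[
\varphi_{ij}(\xi,\eta)=F_i(\xi)+F_j(\eta)-t_{\eps(i,j)}
\]
on $\R^2\times\R^2$. Part~1 of the next lemma will make the apexes pairwise nonadjacent, and part~2 will produce the triangles.

\begin{lemma}\label{lm:regions}
\begin{enumerate}
\item At each point of $D\times D$, at most one of the functions $\varphi_{ij}$ is nonpositive.
\item If $c_{ij}a_xb_y$ is a triangle of $M(m,h)$, then $\varphi_{ij}$ takes both positive and negative values on $e_x\times e_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part~1, suppose that $\varphi_{ij}\leq0$ and $\varphi_{i'j'}\leq0$ at $(\xi,\eta)$ for two different centers. All the functions $F_i$ are nonnegative on $D$, so $F_i(\xi)$, $F_{i'}(\xi)$, $F_j(\eta)$, and $F_{j'}(\eta)$ are less than $h$. By \eqref{eq:local}, both $i'-i$ and $j'-j$ lie in $\{-1,0,1\}$. These differences have the same parity and are not both zero, so both are $\pm1$. In particular the two centers have opposite signs. The inequalities defining $D$ now give
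\[
\varphi_{ij}(\xi,\eta)+\varphi_{i'j'}(\xi,\eta)\geq2(h-1)-t_{+1}-t_{-1}=\frac13,
\]
a contradiction.

For part~2, write $x=hi+u$ and $y=hj+v$ with $(u,v)\in E_\eps$, and let
\[
w=|u|+|v|=\max(|u-v|,|u+v|).
\]
Let $J$ be the set of values of $F_i(\xi)+F_j(\eta)$ on $e_x\times e_y$. By \eqref{eq:range}, $J$ contains $[w-1,w]$, and it contains $[w-2,w]$ if $uv\neq0$.

If $\eps=+1$, then $w\in\{h,h+1\}$, and $w=h+1$ forces $uv\neq0$. Hence $J\supseteq[h-1,h]$. If $\eps=-1$, then $w\in\{h-1,h\}$, and $w=h$ forces $uv\neq0$. Hence $J\supseteq[h-2,h-1]$. In both cases $t_\eps$ is an interior point of $J$.
\end{proof}

\subsection{The polytope}

\begin{proposition}\label{prop:polytope}
There is a simplicial $4$-polytope $Q$ whose boundary complex contains $M(m,h)$ as a subcomplex and has no other vertices. The vertices $a_x$ form a convex polygon around the origin in $\R^2\times\{0\}$, and the vertices $b_y$ form one in $\{0\}\times\R^2$.
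\end{proposition}

\begin{proof}
Replace each short side of $D$ by a very flat circular arc with the same endpoints, bulging outward, and move the division points onto this arc. We obtain a convex polygon $D'$ with exactly $mh$ sides $e'_x$, where $e'_x$ is close to $e_x$.

If the arcs are flat enough, Lemma~\ref{lm:regions} remains true for $D'$ and the sides $e'_x$. Indeed, part~1 says that the second smallest of the values $\varphi_{ij}$ is positive on $D\times D$. This is a continuous function, so it is positive on a neighborhood of $D\times D$. Part~2 amounts to finitely many strict inequalities at corners of the rectangles $e_x\times e_y$.

Let $\alpha_x$ be the vertex of the polar of $D'$ that corresponds to $e'_x$. Define points of $\R^4=\R^2\times\R^2$ by
\[
a_x=(\alpha_x,0),\qquad b_y=(0,\alpha_y),\qquad
c_{ij}=\frac{(p_i,p_j)}{2-\delta\,t_{\eps(i,j)}},
\]
and let $Q$ be their convex hull. The denominators are positive because $\delta<1/h$. Note that $\alpha_{hi}=p_i$, so $c_{ij}$ is the midpoint of $a_{hi}$ and $b_{hj}$, pushed slightly outward. For $(\xi,\eta)\in\R^4$ we have
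\begin{equation}\label{eq:apex}
\langle c_{ij},(\xi,\eta)\rangle
=\frac{2-\delta F_i(\xi)-\delta F_j(\eta)}{2-\delta\,t_{\eps(i,j)}}
=1-\frac{\delta\,\varphi_{ij}(\xi,\eta)}{2-\delta\,t_{\eps(i,j)}} .
\end{equation}

Let $c_{ij}a_xb_y$ be a triangle of $M(m,h)$. By Lemma~\ref{lm:regions}(2), the affine function $\varphi_{ij}$ vanishes at some point $(\xi,\eta)$ in the relative interior of $e'_x\times e'_y$. Consider the linear functional $\ell=\langle\,\cdot\,,(\xi,\eta)\rangle$.
\begin{itemize}
\item Since $\xi$ lies in the relative interior of $e'_x$, we have $\ell(a_x)=1$ and $\ell(a_{x'})<1$ for all $x'\neq x$.
\item Likewise $\ell(b_y)=1$ and $\ell(b_{y'})<1$ for all $y'\neq y$.
\item By \eqref{eq:apex}, $\ell(c_{ij})=1$. By \eqref{eq:apex} and Lemma~\ref{lm:regions}(1), $\ell(c_{i'j'})<1$ for every other center.
\end{itemize}
So the hyperplane $\ell=1$ supports $Q$ and contains exactly the points $a_x$, $b_y$, $c_{ij}$ of our configuration.

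These three points are affinely independent. Otherwise $c_{ij}$ would be an affine combination of $a_x$ and $b_y$. Then \eqref{eq:apex} would be identically $1$ on $e'_x\times e'_y$, contrary to Lemma~\ref{lm:regions}(2). Thus every triangle of $M(m,h)$ is a $2$-face of $Q$. Each point of the configuration belongs to such a triangle, so it is a vertex of $Q$.

It remains to make $Q$ simplicial. Perturb the points $c_{ij}$ generically; the triangles remain faces by Lemma~\ref{lm:standard}(2). The origin is interior to $Q$, so a facet contains at most two of the points $a_x$ and at most two of the points $b_y$. These at most four points are linearly independent. Since the remaining vertices are generic, any five vertices of a facet would be affinely independent, which is impossible. Hence every facet is a tetrahedron.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:surface} and~\ref{prop:polytope} and Lemma~\ref{lm:standard}(1), the surface $M(m,h)$ can be realized as a polyhedral surface in $\R^3$. It is therefore orientable, and \eqref{eq:genus} gives
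\begin{equation}\label{eq:g}
g\bigl(M(m,h)\bigr)=1+\frac{m^2h}2-mh-\frac{m^2}4 .
\end{equation}
For $m=2h$ the surface has $6h^2$ vertices and genus
\[
g_h=2h^3-3h^2+1=(h-1)^2(2h+1).
\]
Given $n\geq24$, take $h=\lfloor\sqrt{n/6}\rfloor$. Then $\gamma(n)\geq g_h=n^{3/2}/(3\sqrt6)-O(n)$.
\end{proof}

\subsection{The case of prescribed genus}

Let $\nu(g)$ be the least number of vertices of a closed orientable surface of genus $g$ in the boundary complex of a simplicial $4$-polytope.

\begin{lemma}\label{lm:sum}
We have $\nu(g+g')\leq\nu(g)+\nu(g')$ and $\nu(g)\leq7g+4$.
\end{lemma}

\begin{proof}
For $s=1,2$, let $M_s$ be a surface in the boundary complex of a simplicial $4$-polytope $Q_s$, and let $T_s$ be a triangle of $M_s$. Stack a new vertex $z_s$ onto a facet containing $T_s$. Then $M_s$ is still a subcomplex, $z_s\notin M_s$, and $T_s\cup\{z_s\}$ is a facet. Form the connected sum along these facets, identifying $T_1$ with $T_2$ and $z_1$ with $z_2$. The two surfaces meet only in the identified triangle. Removing that triangle from their union leaves a closed surface whose genus is the sum of the two genera. This proves the first inequality.

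Clearly $\nu(0)=4$. The $7$-vertex torus has triangles $\{i,i+1,i+3\}$ and $\{i,i+2,i+3\}$, $i\in\Z_7$. By Gale's evenness condition it lies in the boundary of the cyclic $4$-polytope with $7$ vertices (see \cite{Altshuler}). So $\nu(1)\leq7$, and the second inequality follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Let $g\geq g_2=5$, and choose the largest $h$ with $g_h\leq g$. Since $g_h\geq2(h-1)^3$, we have $h\leq(g/2)^{1/3}+1$. Since $g_{h+1}-g_h=6h^2-1$, the remainder $g'=g-g_h$ is $O(g^{2/3})$. Theorem~\ref{thm:main} and Lemma~\ref{lm:sum} give
\[
\nu(g)\leq6h^2+\nu(g')\leq(54g^2)^{1/3}+O(g^{1/3})+\nu(g').
\]
If $g'<5$ we are done. Otherwise the same step applied to $g'$ gives $\nu(g')\leq O(g^{4/9})+\nu(g'')$ with $g''=O(g^{4/9})$, and $\nu(g'')\leq7g''+4$. Hence $\nu(g)\leq(54g^2)^{1/3}+O(g^{4/9})$. Lemma~\ref{lm:standard}(1) completes the proof.
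\end{proof}

\section{The case of two polygons and an independent set}

We now prove that the exponent cannot be improved within the class of Theorem~\ref{thm:upper}. The reason is that a typical triangle at a vertex of $C$ rules out many edges between $A$ and $B$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Label the vertices $a_x$ of $A$ and $b_y$ of $B$ cyclically. Let $e_x$ and $\tilde e_y$ be the corresponding sides of the two polar polygons. The origin is interior to $Q$, so each proper face of $Q$ is the set where some functional $(\xi,\eta)$ attains its maximum value $1$. If the face contains $a_x$ and $b_y$, then $(\xi,\eta)\in e_x\times\tilde e_y$. If it contains no other point of $A\cup B$, then $(\xi,\eta)$ is in the relative interior of this rectangle.

An edge of $Q$ with both ends in $A$ is a side of $\conv A$, and similarly for $B$. So at most $2(|A|+|B|)$ triangles of $M$ have two vertices in $A$ or two in $B$. Every other triangle has the form $c\,a_xb_y$ with $c\in C$. If $C$ is empty, then $f_2(M)\leq2n$ and we are done. Otherwise set
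\[
r=\Bigl\lceil\sqrt{|A||B|/|C|}\,\Bigr\rceil .
\]

By Lemma~\ref{lm:standard}(2) we may perturb $C$ slightly. Thus we may assume that for each $c=(p,q)\in C$, the functional $\langle p,\cdot\rangle$ is nonconstant on every $e_x$, and $\langle q,\cdot\rangle$ is nonconstant on every $\tilde e_y$. Then $\langle p,\cdot\rangle$ has a unique maximum on the polar of $\conv A$. Say that $a_x$ is \emph{near} $c$ if $e_x$ is among the first $r$ sides met when walking from this maximum in either direction. Define nearness of $b_y$ in the same way, using $q$.

At most $4r$ vertices are near a given $c$, and each edge of $M$ lies in two triangles. Hence at most $8r|C|$ triangles $c\,a_xb_y$ have $a_x$ or $b_y$ near $c$. Call the remaining triangles of this form \emph{far}.

Let $c\,a_xb_y$ be far, with $c=(p,q)$, and let $(\xi,\eta)$ be a functional defining this face. Then $\langle p,\xi\rangle+\langle q,\eta\rangle=1$. Let $\sigma\in\{\pm1\}$ be the direction in which $\langle p,\cdot\rangle$ increases along $e_x$, and let $\tau\in\{\pm1\}$ be the direction in which $\langle q,\cdot\rangle$ increases along $\tilde e_y$. Since the triangle is far, the two functionals keep increasing along the next $r$ sides in these directions. So for $1\leq s\leq r$, every functional in $e_{x+s\sigma}\times\tilde e_{y+s\tau}$ exceeds $1$ at $c$. It follows that
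\begin{equation}\label{eq:nonedge}
a_{x+s\sigma}\,b_{y+s\tau}\ \text{ is not an edge of }Q\qquad(1\leq s\leq r).
\end{equation}

Fix $(\sigma,\tau)$, and let $S$ be the set of pairs $(x,y)$ arising from far triangles with these directions. The $r$-element sets
\[
\{(x+s\sigma,\ y+s\tau):1\leq s\leq r\},\qquad(x,y)\in S,
\]
are pairwise disjoint. Indeed, if two of them met, then one of the two pairs of $S$ would belong to the set of the other. This contradicts \eqref{eq:nonedge}, because pairs in $S$ are edges. Hence $|S|\leq|A||B|/r$.

There are four choices of $(\sigma,\tau)$ and two triangles on each edge, so
\[
f_2(M)\leq2(|A|+|B|)+8r|C|+\frac{8|A||B|}r\leq16\sqrt{|A||B||C|}+8n .
\]
Since $|A||B||C|\leq(n/3)^3$, the theorem follows from \eqref{eq:genus}.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} and Euler's formula give
\[
\frac{n^{3/2}}{3\sqrt6}-O(n)\ \leq\ \gamma(n)\ \leq\ \frac{(n-3)(n-4)}{12}.
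\]
The high degrees in our examples are not concentrated at a few vertices. By Lemma~\ref{lm:link-a} and the formula for $|E_\eps|$, every vertex of $M(2h,h)$ has degree between $2h$ and $6h$, which is of order $\sqrt n$.

Any further increase in the order of the lower bound would also improve the bound of K\'arolyi and Solymosi \cite{KS}. To see this, note that the dual graph of a triangulated surface is cubic. At least a quarter of the triangles can therefore be chosen so that no two share an edge, and any two of these meet in at most a vertex. For surfaces in polytopes, we expect that Theorem~\ref{thm:upper} reflects the general behavior.

\begin{conjecture}
A triangulated closed surface in the boundary complex of a $4$-polytope with $n$ vertices has genus $O(n^{3/2})$.
\end{conjecture}

For general polyhedral surfaces, we do not know whether $\gamma(n)=o(n^2)$.

\appendix
\section{Small examples}\label{app}

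The following values come from Proposition~\ref{prop:surface} and \eqref{eq:g}.
\[
\begin{array}{cc|ccc|c}
m&h&f_0&f_1&f_2&g\\ \hline
4&2&24&96&64&5\\
6&3&54&324&216&28\\
8&4&96&768&512&81\\
8&6&128&1152&768&129\\
10&5&150&1500&1000&176
\end{array}
\]
In particular, $M(8,6)$ is a polyhedral surface with $128$ vertices whose genus exceeds its number of vertices. In the series with $2^r$ vertices quoted in the introduction, this first happens at $4096$ vertices.

\end{document}
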